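\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sn}{\mathfrak{s}}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title[Structure theory for nonsymmetric diffusion operators]{Structure theory for nonsymmetric diffusion operators with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

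\begin{document}

\begin{abstract}
We determine the structure of Gromov-Hausdorff limits of diffusion operators $\Delta+Z$ whose Bakry-\'Emery $N$-Ricci tensor is bounded below. The vector field $Z$ need not be a gradient, and no bound on it is assumed. The limits satisfy a synthetic curvature-dimension condition that involves only the transition probabilities, and the class defined by this condition is compact. Every space in the class is rectifiable, has Euclidean tangent cones of one and the same dimension almost everywhere, and its generator is again a Laplacian plus a vector field. We also prove the splitting theorem and the sharp Bishop-Gromov and Bonnet-Myers theorems for these spaces. This extends the main structure theorems for Ricci limits and $RCD(K,N)$ spaces to nonreversible diffusions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
This article is about the singular spaces that arise as limits of nonsymmetric diffusion operators. The model is $L=\Delta+Z$, where $Z$ is a smooth vector field on a complete Riemannian manifold $(M,g)$. For $N<\infty$ its curvature is the tensor
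\[
\ric^N_{M,Z}=\ric_M-\nabla^sZ-\tfrac{1}{N-\dim M}\,Z\otimes Z ,
\]
where $\nabla^sZ$ is the symmetric part of $\nabla Z$. As usual, the bound $\ric^N_{M,Z}\ge K$ includes the requirements that $\dim M\le N$, and that $Z=0$ if $\dim M=N$.

When $Z$ is a gradient, the limits of spaces with $\ric^N_{M,Z}\ge K$ are well understood. The theory began with Cheeger and Colding \cite{CC} and Colding and Naber \cite{CN}. After the work of Lott, Sturm and Villani \cite{LV,St} it was extended to the synthetic class $RCD(K,N)$ \cite{AGS,EKS}. Its main results are Gigli's splitting theorem \cite{Gi}, the rectifiability theorem of Mondino and Naber \cite{MN}, the absolute continuity of the measure \cite{DMR,KM,GP}, and the constancy of the dimension, due to Bru\`e and Semola \cite{BS}. The proofs use a measure for which $L$ is symmetric.

Much less is known for general $Z$. Ketterer \cite{Ke} characterized the bound $\ric^N_{M,Z}\ge K$ by optimal transport and proposed a synthetic condition for metric measure spaces with a $1$-form. For generalized smooth spaces he obtained Bishop-Gromov and Bonnet-Myers theorems, and precompactness under an additional bound on integrals involving $Z$. The smooth splitting theorem is due to Khuri, Woolgar and Wylie \cite{KWW}. Pessoa, Pigola and Setti \cite{PPS} prove volume comparison for invariant measures on smooth manifolds. The work on limits that we know of assumes control of the drift \cite{ZZ,GKW}. For instance, Galloway, Khuri and Woolgar \cite{GKW} prove an almost splitting theorem when $|Z|+|\operatorname{div}Z|$ is bounded, and they ask to what extent the curvature bound descends to the cross-section. A bounded drift disappears under blow-up. The curvature bound alone, however, allows $Z$ to be of size $1/r$ at arbitrarily small scales $r$, as in the cones of \cite[Section 6]{Ke}.

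We develop the theory with no assumption on $Z$. To this end we state the curvature bound without a measure and without a vector field. Let $h^x_t$ be the transition probabilities of a Markov semigroup $P_t$ on a proper geodesic space $(X,d)$. Put
\[
a_t=\int_0^te^{2Ks}ds,\qquad b_t=e^{-2Kt}a_t,\qquad \ell_t=\int_0^t\sqrt{\tfrac{N}{2a_s}}\,ds .
\]
For $K=0$ these are $t$, $t$ and $\sqrt{2Nt}$. The \emph{diffusion curvature-dimension condition} $DCD(K,N)$ consists of three inequalities:
\begin{align}
\Ent(h^x_t|h^y_t)&\le \frac{d(x,y)^2}{4a_t},\tag{H}\label{H}\\
W_2(\nu,h^x_t)^2&\le 4b_t\Ent(\nu|h^x_t),\tag{T}\label{T}\\
W_2(h^x_s,h^y_t)^2&\le \max\{e^{-2Ks},e^{-2Kt}\}\,d(x,y)^2+(\ell_t-\ell_s)^2.\tag{W}\label{W}
\end{align}
On manifolds these are Wang's log-Harnack inequality, Talagrand's inequality for the heat kernel, and Kuwada's space-time Wasserstein control \cite{Wa,Ku}. Describing curvature by kernels alone is an idea that we take from Ollivier \cite{Ol} and from Bamler's metric flows \cite{Ba}.

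For $\Delta+Z$ the condition is equivalent to $\ric^N_{M,Z}\ge K$ (Theorem \ref{smooth}). The class of pointed $DCD(K,N)$ spaces is compact (Theorem \ref{compact}). In particular, the additional hypothesis in the precompactness theorem of \cite{Ke} can be dropped. A $DCD(0,N)$ space that contains a line splits, and the cross-section satisfies $DCD(0,N-1)$ (Theorem \ref{split}). By compactness this gives metric almost splitting for arbitrary $Z$, and it answers the question of \cite{GKW} for limit spaces. The sharp Laplacian comparison, Bonnet-Myers and Bishop-Gromov theorems hold as well (Theorem \ref{comparison}).

A compact $DCD(K,N)$ space has a unique invariant probability measure $\mu$. On a noncompact one we fix a point $o$ and put $\mu=\int_0^\infty e^{-t}h^o_t\,dt$. In both cases $\mu$ has the same null sets as each $h^x_t$, $t>0$. Our main result is the following.

\begin{theorem}\label{main}
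Let $(X,d,h)$ satisfy $DCD(K,N)$, and assume that $X$ is not a point. For instance, $X$ may be any nontrivial pointed Gromov-Hausdorff limit of complete manifolds with $\ric^N_{M_i,Z_i}\ge K$. Then there is an integer $n\in[1,N]$ such that the following hold.
\begin{itemize}
\item[(i)] At $\mu$-almost every point, every tangent cone is $\R^n$ with its standard heat kernel.
\item[(ii)] For every $\epsilon>0$, $\mu$-almost all of $X$ is covered by countably many Borel sets that are $(1+\epsilon)$-bi-Lipschitz to subsets of $\R^n$. On a set of full measure, $\mu=\theta\,\mathcal H^n$ with $0<\theta<\infty$.
\item[(iii)] The energy $\int|\nabla f|^2d\mu$ is a closable quadratic form. Let $\Delta_\mu$ be its generator, and let $L$ be the generator of $P_t$ in $L^2(\mu)$. There is a measurable vector field $Z_\mu$ such that every bounded $u\in D(\Delta_\mu)$ belongs to $D(L)$ and
\[
Lu=\Delta_\mu u+du(Z_\mu).
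\]
\item[(iv)] If $\diam X\le D$, then for every $r>0$
\[
\iint\Big(\log\frac{\mu(B_r(x))}{\mu(B_r(y))}\Big)^2d\mu(x)\,d\mu(y)\le C(K,N,D).
\]
\end{itemize}
\end{theorem}

One cannot obtain this by replacing $Z$ with a gradient, since all uniform curvature bounds may then be lost (Example \ref{example}). In particular, convexity of the entropy relative to $\mu$ is not available. We derive the splitting theorem from the case of equality in \eqref{H}. For the dimension we use the entropy $S_t(x)=\Ent(h^x_t|\mu)$, which grows like $\frac12n(x)\log\frac1t$ at a point of dimension $n(x)$. We show that $\int S_t\,\Delta_\mu u\,d\mu$ stays bounded as $t\to0$, and this forces $n(x)$ to be constant. Neither argument uses Hessians or flows of vector fields.

We do not claim that $Z_\mu$ is square integrable, and we do not compare $DCD(K,N)$ with the condition of \cite{Ke} on nonsmooth spaces.

\section{Preliminaries}

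\noindent\textbf{Metric spaces.}
Throughout, $(X,d)$ is proper and geodesic, $B_r(x)$ is the open ball, and $d_q=d(q,\cdot)$. The space of bounded Lipschitz functions is $\Lip_b$. We write
\[
|\nabla f|(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}.
\]
For fixed $x$ this is a seminorm in $f$. For Lipschitz $f$ it bounds the derivative of $f$ along unit speed geodesics.

\smallskip
\noindent\textbf{Entropy and transport.}
For probability measures, $\Ent(\nu|\sigma)=\int\log\frac{d\nu}{d\sigma}d\nu$ if $\nu\ll\sigma$, and it is $+\infty$ otherwise. It is jointly convex and weakly lower semicontinuous. We use Pinsker's inequality and the following standard facts:
\begin{gather}
\log\int e^fd\sigma=\sup_\nu\Big(\int f\,d\nu-\Ent(\nu|\sigma)\Big),\label{gibbs}\\
\nu(A)\log\frac1{\sigma(A)}\le\Ent(\nu|\sigma)+\log2,\label{sets}\\
(\nu\wedge\sigma)(X)\ge\tfrac12e^{-\Ent(\nu|\sigma)}.\label{overlap}
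\end{gather}
The $L^2$-Wasserstein space is $(\mathcal P^2(X),W_2)$.

\begin{lemma}\label{dual}
If $f$ is Lipschitz and $W_2(\nu_i,\nu)\to0$, then
\[
\Big|\int f\,d\nu_i-\int f\,d\nu\Big|\le\big(\||\nabla f|\|_{L^2(\nu)}+o(1)\big)W_2(\nu_i,\nu).
\]
\end{lemma}
\begin{proof}
Let $g_r(z)=\sup_{0<d(z,w)<r}|f(w)-f(z)|/d(z,w)$. Then $|f(w)-f(z)|\le g_r(z)d(z,w)+\Lip(f)d(z,w)^2/r$. Integrate against an optimal coupling, and use that $g_r\downarrow|\nabla f|$ as $r\downarrow0$.
\end{proof}

\noindent\textbf{Two results from analysis.}
The first is the maximal ergodic theorem \cite{Kr}. If $T$ is a positive contraction of $L^1(\mu)$ and of $L^\infty(\mu)$, then
\[
\mu\Big(\sup_m\Big|\frac1m\sum_{j<m}T^jg\Big|>\Lambda\Big)\le\frac{\|g\|_1}\Lambda.
\]
The same holds for the time averages of a strongly continuous semigroup of such operators. The second result is due to Bogachev, Krylov and R\"ockner \cite[Theorem 2.1]{BKR}.

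\begin{theorem}\label{bkr}
Let $\nu$ be a finite nonnegative measure on $\R^k$, and let $A$ be a bounded Borel field of nonnegative symmetric matrices. Suppose that $|\int\sum A_{jl}\partial_j\partial_l\psi\,d\nu|\le C\|\psi\|_{C^1}$ for all $\psi\in C_c^\infty(\R^k)$. Then $(\det A)^{1/k}\nu$ is absolutely continuous with respect to Lebesgue measure.
\end{theorem}

\section{Curvature-dimension condition for diffusion spaces}

\begin{definition}
A \emph{diffusion space} $(X,d,h)$ is a proper geodesic space with Borel kernels $h^x_t\in\mathcal P^2(X)$, $t\ge0$, such that $h^x_0=\delta_x$ and the operators $P_tf(x)=\int f\,dh^x_t$ form a semigroup. Let $K\in\R$ and $N\in[0,\infty)$. The space satisfies $DCD(K,N)$ if \eqref{H} and \eqref{T} hold for $t>0$ and \eqref{W} holds for $s,t\ge0$, for all $x,y\in X$ and all probability measures $\nu$.
\end{definition}

The condition becomes weaker when $K$ decreases or $N$ increases. The rescaled space $(X,d/r,(h_{r^2t})_t)$ satisfies $DCD(r^2K,N)$. Values $N<1$ and one-point spaces are admitted only as cross-sections and limits. Otherwise $(X,d,h)$ is a $DCD(K,N)$ space with $N\ge1$ that is not a point. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $K$ and $N$, and estimates containing them are meant for $r,t\le1$. We write $\nu P_t=\int h^x_t\,d\nu(x)$ and $V_tf=P_t(f^2)-(P_tf)^2$.

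Taking $s=0$ in \eqref{W} gives
\begin{equation}\label{moment}
P_t(d_q^2)\le\max\{1,e^{-2Kt}\}d_q^2+\ell_t^2,\qquad\text{hence}\qquad P_td_q\le d_q+C(d_q+d_q^{-1})t .
\end{equation}
In particular, $|P_tf-f|\le\ell_t\Lip(f)\le C\sqrt t\Lip(f)$. By \eqref{T},
\[
\int f\,d\nu-P_tf(x)\le\Lip(f)W_2(\nu,h^x_t)\le\Ent(\nu|h^x_t)+b_t\Lip(f)^2.
\]
So \eqref{gibbs} and truncation give, for Lipschitz $f$,
\begin{equation}\label{herbst}
P_te^f\le\exp\big(P_tf+b_t\Lip(f)^2\big),\qquad\text{hence}\qquad\int d_x^3\,dh^x_t\le Ct^{3/2}.
\end{equation}

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] The measures $h^x_t$, $x\in X$, $t>0$, are mutually absolutely continuous and have full support.
\item[(ii)] As $t\to0$, all limit points of $-4t\log h^x_t(B_\epsilon(z))$ lie between $(d(x,z)-\epsilon)_+^2$ and $d(x,z)^2$.
\item[(iii)] There is $c_0=c_0(K,N)\in(0,1)$ such that $h^y_{c_0r^2}(B_r(x))\ge c$ whenever $d(x,y)\le3r$.
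\end{itemize}
\end{lemma}
\begin{proof}
For fixed $t$ the measures are equivalent by \eqref{H}, and then $h^x_{s+t}=\int h^y_t\,dh^x_s(y)$ is equivalent to them. By \eqref{moment}, $h^z_t(B_\epsilon(z))\ge1-\ell_t^2/\epsilon^2$. This gives full support. Together with \eqref{sets} and \eqref{H} it also gives (iii) and the upper bound in (ii). The lower bound in (ii) follows from Markov's inequality and \eqref{herbst} with $f=(d(x,z)-\epsilon)_+d_x/2t$.
\end{proof}

\noindent\textbf{Compactness.}
We say that pointed diffusion spaces $X_i$ \emph{converge} to $X$ if they converge in the pointed Gromov-Hausdorff sense, realized in a common proper metric space, and $W_2(h^{i,x_i}_{t_i},h^x_t)\to0$ whenever $(x_i,t_i)\to(x,t)$.

\begin{theorem}\label{compact}
Let $K_i\to K$. Every sequence of pointed $DCD(K_i,N)$ spaces has a subsequence that converges to a $DCD(K,N)$ space. A compact $DCD(K,N)$ space has a unique invariant probability measure. If the diameters are bounded, these measures converge along the subsequence to the invariant measure of the limit.
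\end{theorem}
\begin{proof}
By Lemma \ref{basic}(iii), a ball of radius $3r$ contains the centres of at most $1/c$ disjoint balls of radius $r$. So it is covered by $1/c$ balls of radius $2r$. Since the spaces are geodesic, it follows by induction that a ball of radius $jr$ is covered by $c^{-j}$ such balls. Gromov's theorem gives a proper geodesic limit $X$, with the convergence realized in a proper space $Y$.

On bounded sets, the maps $(x,t)\mapsto h^{i,x}_t\in\mathcal P^2(Y)$ are equicontinuous by \eqref{W}. By \eqref{moment} and \eqref{herbst} their values have bounded third moments, and so lie in a compact set. The Arzel\`a-Ascoli theorem gives limits $h^x_t\in\mathcal P^2(X)$. For $f\in\Lip_b(Y)$ the functions $P^i_tf$ are uniformly Lipschitz and converge to $P_tf$. Hence $P_t$ is a semigroup. Inequality \eqref{W} passes to the limit, and so does \eqref{H}, by lower semicontinuity. By Kantorovich duality and \eqref{gibbs}, \eqref{T} says that $\log\int e^gdh^x_t\le\int f\,dh^x_t$ for all $f,g\in C_b(Y)$ with $g(z)-f(w)\le d(z,w)^2/4b_t$. In this form it passes to the limit with any constant larger than $b_t$, and therefore with $b_t$.

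If $X$ is compact, then \eqref{H} and \eqref{overlap} show that $\nu\mapsto\nu P_1$ is a strict contraction in total variation. Its fixed point is invariant under every $P_t$, because the operators commute. Weak limits of invariant measures are invariant, which proves the last claim.
\end{proof}

A \emph{tangent cone} at $x$ is a limit of $(X,d/r_i,(h_{r_i^2t})_t,x)$ with $r_i\to0$. It satisfies $DCD(0,N)$. A \emph{blow-up} $\hat f$ of a Lipschitz function $f$ is a limit of $(f-f(x))/r_i$ along such a sequence.

\smallskip
\noindent\textbf{Gradient estimates.}
The next estimates are infinitesimal forms of \eqref{H}, \eqref{T} and \eqref{W}. The arguments are standard, and the last one follows \cite{Ku}.

\begin{proposition}\label{gradient}
Let $t>0$. For bounded Borel $f$, the function $P_tf$ is Lipschitz, and
\begin{gather}
|P_tf(x)-P_tf(y)|^2\le4e^{d(x,y)^2/4a_t}\big(V_tf(x)+V_tf(y)\big),\label{G0}\\
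2a_t|\nabla P_tf|^2\le V_tf.\label{G1}
\end{gather}
For $f\in\Lip_b$, the derivative $\partial_tP_tf$ exists and is continuous on $X\times(0,\infty)$, and
\begin{gather}
V_tf\le2b_tP_t|\nabla f|^2,\label{G2}\\
e^{2Kt}|\nabla P_tf|^2+\tfrac{2a_t}N(\partial_tP_tf)^2\le P_t|\nabla f|^2.\label{G3}
\end{gather}
All four inequalities hold at every point.
\end{proposition}
\begin{proof}
The Lipschitz property follows from \eqref{H} and Pinsker's inequality. For \eqref{G0}, bound the left side by $2|f-P_tf(x)|^2+2|f-P_tf(y)|^2$, integrate against $h^x_t\wedge h^y_t$, and use \eqref{overlap}.

Apply \eqref{gibbs} to $\lambda d(x,y)(f-P_tf(x))$ with $\sigma=h^x_t$ and $\nu=h^y_t$, and let $y\to x$. This gives $|\lambda||\nabla P_tf|\le\frac1{4a_t}+\frac{\lambda^2}2V_tf$ for all $\lambda\in\R$, which is \eqref{G1}.

The measure $\nu_\epsilon=(1+\epsilon(f-P_tf(x)))h^x_t$ has entropy $\frac{\epsilon^2}2V_tf(x)+o(\epsilon^2)$ relative to $h^x_t$, and $\int f\,d\nu_\epsilon-P_tf(x)=\epsilon V_tf(x)$. So \eqref{T} and Lemma \ref{dual} give \eqref{G2}.

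Fix $s>0$. By \eqref{W} the quotients $(P_{s+\tau}f-P_sf)/\tau$ are uniformly bounded. Let $g$ be a weak$^*$ limit point in $L^\infty(h^o_1)$ as $\tau\downarrow0$, where $o$ is any point. By Lemma \ref{basic}(i), $P_tf-P_sf=\int_0^{t-s}P_rg\,dr$ for $t>s$. Thus $\partial_tP_tf=P_{t-s}g$, and this is continuous.

Now choose $y_i\to x$ realizing $|\nabla P_tf|(x)$, with increments of a fixed sign. Put $\delta_i=d(x,y_i)$ and $t_i=t+\lambda\delta_i$. Lemma \ref{dual} for $h^{y_i}_{t_i}\to h^x_t$, together with \eqref{W}, gives
\[
\big|\pm|\nabla P_tf|+\lambda\partial_tP_tf\big|^2\le\Big(e^{-2Kt}+\frac{N\lambda^2}{2a_t}\Big)P_t|\nabla f|^2
\]
at $x$. Optimizing over $\lambda\in\R$ gives \eqref{G3}.
\end{proof}

\noindent\textbf{The reference measure.}
Let $\mu$ be as in the introduction. It is equivalent to the kernels. It has finite second moment, since $\ell_t$ is concave. In both the compact and the noncompact case,
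\begin{equation}\label{excessive}
\mu P_t\le e^t\mu,\qquad\text{hence}\qquad\Big|\int(P_tf-f)\,d\mu\Big|\le2(e^t-1)\sup|f|.
\end{equation}
So $e^{-t}P_t$ is a contraction of every $L^p(\mu)$, and the semigroup is strongly continuous for $p<\infty$. Norms $\|\cdot\|_p$ refer to $\mu$. We put
\[
S_t(x)=\Ent(h^x_t|\mu).
\]
This is an analogue of the pointed Nash entropy of Hein and Naber \cite{HN}.

\begin{lemma}\label{measure}
\begin{itemize}
\item[(i)] $\mu(B_{(j+1)r}(x))\le C\mu(B_{jr}(x))$ for all integers $j\ge1$.
\item[(ii)] $|S_t(x)+\log\mu(B_{\sqrt t}(x))|\le C$.
\item[(iii)] Let $x$ be a Lebesgue point of a bounded Borel function $g$, and let $R>0$. Then $P_tg(y)\to g(x)$ as $t\to0$, uniformly for $d(x,y)\le R\sqrt t$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $y\in B_{(j+1)r}(x)$, then $B_{jr}(x)$ contains a ball of radius $r$ centred within distance $2r$ of $y$. Integrate Lemma \ref{basic}(iii) over these $y$ and use \eqref{excessive}.

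(ii) Let $B=B_{\sqrt t}(x)$ and $\sigma=\mu(B)^{-1}\int_Bh^z_t\,d\mu(z)$. By \eqref{excessive}, convexity and \eqref{H},
\begin{equation}\label{sigma}
\sigma\le\frac{e}{\mu(B)}\,\mu,\qquad\Ent(h^y_t|\sigma)\le C(1+R)^2\quad\text{if }d(x,y)\le R\sqrt t .
\end{equation}
For $y=x$ this gives $S_t(x)\le C-\log\mu(B)$. By (i), $\int e^{-d_x^2/t}d\mu\le C\mu(B)$. The reverse bound therefore follows from \eqref{gibbs} with $f=-d_x^2/t$, and \eqref{moment}.

(iii) The set $A=\{|g-g(x)|>\epsilon\}$ has density zero at $x$. By (i) and \eqref{sigma}, $\sigma(A\cap B_{R'\sqrt t}(x))\to0$ for each $R'$. By \eqref{sets} the same is true with $h^y_t$ in place of $\sigma$. The mass of $h^y_t$ outside $B_{R'\sqrt t}(x)$ is at most $C(1+R^2)/R'^2$.
\end{proof}

By (i), $\mu$ is locally doubling, so the Lebesgue differentiation theorem holds. It also follows from (i) that, for any fixed point $o$,
\begin{equation}\label{dominate}
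|\log\mu(B_r(x))|\le C\big(1+d(o,x)+|\log r|\big)+|\log\mu(B_1(o))|.
\end{equation}
In particular, $S_t\in L^2(\mu)$.

\smallskip
\noindent\textbf{The energy.}
The next two statements take the place of Cheeger's theory \cite{Ch}.

\begin{lemma}\label{bloup}
Let $f\in\Lip_b$, and let $G\ge0$ be a bounded Borel function with $|\nabla P_tf|^2\le e^{-2Kt}P_tG$ for all $t>0$. If $x$ is a Lebesgue point of $G$, then
\[
|f(y)-f(z)|\le G(x)^{1/2}d(y,z)+o(r)\qquad\text{for }y,z\in B_r(x).
\]
\end{lemma}
\begin{proof}
Let $t=(\epsilon r)^2$. By Lemma \ref{measure}(iii), $|\nabla P_tf|\le G(x)^{1/2}+o(1)$ on $B_{2r}(x)$. Integrate along a geodesic from $y$ to $z$, and use $|P_tf-f|\le C\epsilon r\Lip(f)$. Since $\epsilon$ is arbitrary, the claim follows.
\end{proof}

\begin{proposition}\label{energy}
For $f\in\Lip_b$ we have $V_tf/2t\to|\nabla f|^2$ in $L^1(\mu)$ as $t\to0$. The functional $\E(f)=\int|\nabla f|^2d\mu$ on $\Lip_b$ is a closable quadratic form in $L^2(\mu)$.
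\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{liminf}
\liminf_{s\to0}\E(P_sf)\ge\E(f).
\end{equation}
Choose $s_i\to0$ realizing the lower limit, such that $|\nabla P_{s_i}f|^2\to G$ weakly$^*$ in $L^\infty(\mu)$. By \eqref{G3}, $|\nabla P_{t+s_i}f|^2\le e^{-2Kt}P_t|\nabla P_{s_i}f|^2$. The right side converges pointwise and boundedly to the continuous function $e^{-2Kt}P_tG$. Integrating along geodesics, we get $|\nabla P_tf|^2\le e^{-2Kt}P_tG$. Lemma \ref{bloup} now gives $|\nabla f|^2\le G$ almost everywhere, and \eqref{liminf} follows.

By \eqref{G2}, $V_tf/2t$ is bounded above by functions that converge to $|\nabla f|^2$ in $L^1$. By \eqref{G1} and \eqref{liminf}, the lower limit of its integral is at least $\E(f)$. This proves the convergence, and hence $\E$ is quadratic. Finally, \eqref{G3}, \eqref{excessive} and \eqref{liminf} give $\E(f)=\sup_{t>0}e^{(2K-1)t}\E(P_tf)$. Each term is continuous in $L^2(\mu)$ by \eqref{G1}. So $\E$ is lower semicontinuous, and therefore closable.
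\end{proof}

Thus $\Gamma(f,g)=\frac14(|\nabla(f+g)|^2-|\nabla(f-g)|^2)$ is bilinear as a map into $L^1(\mu)$. It satisfies the chain rule, because it is the limit of the covariances divided by $2t$. The closure of $\E$ is a symmetric Dirichlet form, and $\Gamma$ and the chain rule extend to its domain $D(\E)$. We write $\Gamma(f)=\Gamma(f,f)$ and denote the generator by $\Delta_\mu$. Since $\E(P_tf)\le e^{(1-2K)t}\E(f)$, the semigroup $P_t$ is strongly continuous on $D(\E)$.

We record two consequences. First, for bounded $f\in D(\E)$,
\begin{equation}\label{G4}
e^{2Kt}|\nabla P_tf|^2\le P_t\Gamma(f)\qquad\text{at every point.}
\end{equation}
Indeed, this holds almost everywhere by \eqref{G3}, approximation and \eqref{G1}. Use it at time $t/2$, and then apply \eqref{G3} to the Lipschitz function $P_{t/2}f$. In particular, functions of zero energy are constant.

Second, let $U=(u_1,\dots,u_k)\in(\Lip_b)^k$ and $\psi\in C^3(\R^k)$. Expand $\psi$ around $P_tU(x)$ and use \eqref{herbst} for the remainder. We obtain
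\begin{equation}\label{taylor}
P_t(\psi(U))=\psi(P_tU)+t\sum_{j,l}\partial_j\partial_l\psi(U)\Gamma(u_j,u_l)+o(t)\qquad\text{in }L^1(\mu).
\end{equation}

\section{The case of Riemannian manifolds}

\begin{theorem}\label{smooth}
Let $(M,g)$ be complete and connected, and let $Z$ be a smooth vector field. Then $\ric^N_{M,Z}\ge K$ if and only if the diffusion generated by $L=\Delta+Z$ does not explode and its transition probabilities satisfy $DCD(K,N)$.
\end{theorem}
\begin{proof}
This combines known results. The bound $\ric_M-\nabla^sZ\ge K$ implies non-explosion, the log-Harnack inequality
\[
P_t\log f(x)\le\log P_tf(y)+d(x,y)^2/4a_t ,
\]
and the inequality $P_t(f\log f)-P_tf\log P_tf\le b_tP_t(|\nabla f|^2/f)$; see \cite[Chapter 2]{Wa}. The first inequality is \eqref{H}, by duality. The second implies \eqref{T}, by the Otto-Villani theorem \cite{OV,GL}. Inequality \eqref{W} follows from \cite[Theorem 2.6]{Ku} with $p=2$. There the coefficient of $d(x,y)^2$ is the inverse square of an average of $e^{Kr}$ over $[s,t]$, which is at most our coefficient.

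Conversely, expand \eqref{G3} at $t=0$ for $f\in C_c^\infty(M)$. This gives
\[
\tfrac12L|\nabla f|^2-\langle\nabla f,\nabla Lf\rangle\ge K|\nabla f|^2+\tfrac1N(Lf)^2 ,
\]
which is equivalent to $\ric^N_{M,Z}\ge K$ by Bochner's formula \cite{BGL}.
\end{proof}

\begin{remark}
The heat flow of an $RCD(K,N)$ space also satisfies $DCD(K,N)$. See \cite{AGS} for \eqref{H}, \cite{Sa,GL} for the ingredients of \eqref{T}, and \cite{AGS,EKS,Ku} for \eqref{W}. We do not use this.
\end{remark}

\begin{example}\label{example}
There are metrics $g_m$ of bounded diameter on the $3$-torus, and vector fields $Z_m$, with the following properties. The tensors $\ric^4_{g_m,Z_m}$ are bounded below uniformly in $m$. But if $\ric_{g_m}+\nabla^2f\ge-\Lambda$ for some smooth $f$ and some $\Lambda\ge1$, then $\Lambda\ge c\sqrt m$. In this example, constants are independent of $m$.

Use coordinates $x,y,z\in[-\pi,\pi]$ and the flat metric $\delta$. Fix a smooth function $\rho\ge0$, supported in $[-1,1]$, with a small integral $\epsilon>0$. Put $\rho_m(x)=m\rho(mx)$. Let $w(x)$ and $v(x)$ be the periodic solutions of
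\[
w''=\tfrac\epsilon{2\pi}-\rho_m,\quad w(0)=0,\qquad v''=m^2v-\rho_m .
\]
Let $g_m=\delta+k$, where $k=w\,\delta+v\cos(my)(dy\otimes dz+dz\otimes dy)$. Then
\[
|k|\le C\epsilon(|x|+\tfrac1m),\qquad|\partial k|\le C,\qquad|\partial^2k|\le C(1+me^{-m|x|}).
\]
So the nonlinear terms of the Ricci tensor are bounded, and
\[
\ric_{g_m}=-\tfrac12\Delta_\delta k+\nabla^s\alpha+O(1),\qquad\alpha=\operatorname{div}k-\tfrac12d\tr k=-\tfrac12w'dx-mv\sin(my)\,dz .
\]
The form $\alpha$ is bounded, and $-\Delta_\delta k\ge-\frac\epsilon{2\pi}\delta$. So the vector field $Z_m$ dual to $\alpha$ has the first property.

Suppose that $R=\ric_{g_m}+\nabla^2f+\Lambda g_m\ge0$. By averaging we may assume that $f$ does not depend on $z$. The circle $\{y=\pi/2m,\ z=0\}$ is a closed geodesic, and $\ric_{xx}=\rho_m+O(1)$ on it. Integrating along it gives $|\partial_xf|\le C\Lambda$ and $\int R_{xx}\,dx\le C\Lambda$. On this circle we also have $(\nabla^2f)_{xz}=0$ and $|(\nabla^2f)_{zz}|\le C|\partial_xf|$. For large $m$ and $x\in[\frac1m,\frac2m]$ it follows that
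\[
R_{zz}\le C\Lambda,\qquad|R_{xz}|=\tfrac m2|v'|+O(1)\ge cm.
\]
Since $R_{xz}^2\le R_{xx}R_{zz}$, we get $\int R_{xx}\,dx\ge cm/\Lambda$. Hence $\Lambda^2\ge cm$.
\end{example}

\section{Geometric consequences}

\noindent\textbf{The splitting theorem.}
Let $\gamma^a_t$ be the Gaussian measure on $\R$ with mean $a$ and variance $2t$. In the symmetric case, splitting has been derived from equality in a gradient estimate in \cite{ABS}. Here we use equality in \eqref{H}.

\begin{lemma}\label{splitlemma}
Let $(X,d,h)$ satisfy $DCD(0,N)$ with $N\ge0$. Let $u$ be $1$-Lipschitz with $P_tu=u$ for all $t$. Assume that for all $x\in X$ and $s>0$ there is $x'$ with $u(x)-u(x')=d(x,x')=s$. Then $N\ge1$, and $X$ is isometric to $\R\times Y$ with $u$ as first coordinate. Moreover $h^{(a,y)}_t=\gamma^a_t\otimes\bar h^y_t$, where $(Y,\bar h)$ satisfies $DCD(0,N-1)$.
\end{lemma}
\begin{proof}
\textbf{1.} Fix $x$, $s$, $x'$ and $t>0$. Put $f=-\frac s{2t}(u-u(x))$ and $I=P_te^f(x)$. Then $P_tf(x')=s^2/2t$, and $\log I\le s^2/4t$ by \eqref{herbst}. By \eqref{H},
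\[
0\le\Ent\big(h^{x'}_t\,\big|\,I^{-1}e^fh^x_t\big)=\Ent(h^{x'}_t|h^x_t)-P_tf(x')+\log I\le\frac{s^2}{4t}-\frac{s^2}{2t}+\frac{s^2}{4t}=0 .
\]
Equality holds throughout, and so
\begin{equation}\label{tilt}
h^{x'}_t=\exp\Big(-\frac{2s(u-u(x))+s^2}{4t}\Big)h^x_t .
\end{equation}
Evaluate this on $B_\epsilon(z)$. Let $t\to0$ and then $\epsilon\to0$. Lemma \ref{basic}(ii) gives $d(x',z)^2=d(x,z)^2+2s(u(z)-u(x))+s^2$. Equivalently,
\begin{equation}\label{pythagoras}
d(x',z)^2-(u(x')-u(z))^2=d(x,z)^2-(u(x)-u(z))^2\qquad\text{for all }z .
\end{equation}
So $x'=F_s(x)$ is unique, and $F_sF_{s'}=F_{s+s'}$. Applying \eqref{pythagoras} in both variables shows that $F_s$ preserves distances.

\textbf{2.} Let $\pi$ be an optimal coupling of $h^x_t$ and $h^{F_sx}_t$. By \eqref{W},
\[
s=\int(u(z)-u(w))\,d\pi(z,w)\le W_2(h^x_t,h^{F_sx}_t)\le s .
\]
Hence $w=F_sz$ for $\pi$-almost every $(z,w)$, and $(F_s)_\star h^x_t=h^{F_sx}_t$. This measure has full support, so the closed set $F_s(X)$ is all of $X$. Thus the $F_s$ extend to a group of isometries. Let $Y=u^{-1}(0)$. By \eqref{pythagoras}, the map $(a,y)\mapsto F_{-a}y$ is an isometry from $\R\times Y$ onto $X$.

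\textbf{3.} By \eqref{tilt} and Step 2, the Radon measure $e^{(u-u(x))^2/4t}h^x_t$ is invariant under all $F_s$. So it is the product of Lebesgue measure with a measure on $Y$. This gives $h^{(a,y)}_t=\gamma^a_t\otimes\bar h^y_t$, where $\bar h^y_t$ does not depend on $a$, by Step 2. The semigroup property passes to $\bar h$. Both $\Ent$ and $W_2^2$ are additive on products, so \eqref{H} and \eqref{T} pass to $\bar h$ as well. Since $W_2(\gamma^0_s,\gamma^0_t)^2=2(\sqrt t-\sqrt s)^2$, we find that $N\ge1$ and that $\bar h$ satisfies \eqref{W} with $N-1$.
\end{proof}

\begin{theorem}[Splitting]\label{split}
A $DCD(0,N)$ space that contains a line is the product of $(\R,\gamma)$ and a $DCD(0,N-1)$ space.
\end{theorem}
\begin{proof}
Let $\xi$ be the line, and let $u^\pm=\lim_{R\to\infty}(d_{\xi(\pm R)}-R)$. By \eqref{moment}, $P_td_q\le d_q+Nt/d_q$, and so $P_tu^\pm\le u^\pm$. The function $u^++u^-$ is nonnegative and vanishes at $\xi(0)$. Since $h^{\xi(0)}_t$ has full support, it vanishes identically. Hence $P_tu^+=u^+$. Rays asymptotic to $\xi$ provide the points $x'$, and Lemma \ref{splitlemma} applies.
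\end{proof}

By iteration, every $DCD(0,N)$ space is a product $\R^m\times Y$, where $m\le N$, the factor $\R^m$ carries the standard heat kernel, and $Y$ contains no line. Every line lies in a slice $\R^m\times\{y\}$, so $m$ is determined by the metric. We call $m$ the \emph{rank}. A function $u$ as in Lemma \ref{splitlemma} is, up to a constant, the Busemann function of a line. It is therefore an affine function of the $\R^m$-coordinate, with gradient of length one.

\smallskip
\noindent\textbf{Comparison theorems.}
Inequality \eqref{W} alone leads to a Laplacian comparison that is not sharp for $K\ne0$; see the remarks in \cite[Section 2]{Ku}. The next lemma lets us remove the radial direction.

\begin{lemma}\label{distance}
Let $x\ne q$ and $r_i\to0$, and suppose that $P_{r_i^2}d_q(x)-d_q(x)=o(r_i)$. Then every blow-up of $d_q$ at $x$ along a subsequence of $(r_i)$ satisfies the assumptions of Lemma \ref{splitlemma}. In particular, $V_{r_i^2}d_q(x)/2r_i^2\to1$.
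\end{lemma}
\begin{proof}
Let $u$ be the blow-up. Let $\hat P_t$ and $\hat x$ be the semigroup and the base point of the tangent cone. Geodesics to $q$ provide the points $x'$. By \eqref{moment}, $\hat P_tu\le u$. So $t\mapsto\hat P_tu(\hat x)$ is nonincreasing, and by assumption it is constant on $[0,1]$. Hence $\hat P_{1/2}(u-\hat P_tu)(\hat x)=0$ for $t\le\frac12$. By full support, $\hat P_tu=u$ for these $t$, and then for all $t$.
\end{proof}

For $N>1$ let $\sn$ solve $\sn''+\frac K{N-1}\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. Let $R_0=\pi\sqrt{(N-1)/K}$ if $K>0$, and $R_0=\infty$ otherwise.

\begin{theorem}\label{comparison}
Let $(X,d,h)$ satisfy $DCD(K,N)$ with $N>1$, and let $q\in X$.
\begin{itemize}
\item[(i)] If $0<d_q(x)<R_0$, then
\[
m(x):=\limsup_{t\downarrow0}\frac{P_td_q(x)-d_q(x)}t\le(N-1)\frac{\sn'}{\sn}(d_q(x)).
\]
\item[(ii)] $\diam X\le R_0$.
\item[(iii)] If $X$ is compact, then $r\mapsto\mu(B_r(q))/\int_0^r\sn^{N-1}$ is nonincreasing on $(0,R_0)$.
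\end{itemize}
\end{theorem}
\begin{proof}
Let $y$ be an interior point of a geodesic from $q$ to $x$, and put $\delta=d(x,y)$. The function $d_q+d_x$ is minimal at $y$. So \eqref{moment} gives
\begin{equation}\label{interior}
P_td_q(y)-d_q(y)\ge-C(\delta+\delta^{-1})t .
\end{equation}
Thus (ii) follows from (i), because the bound in (i) tends to $-\infty$ at $R_0$ if $K>0$.

(i) We may assume that $m(x)>-\infty$. Let $t\to0$ along a sequence that realizes $m(x)$, and let $s=\lambda^2t$ with $\lambda>0$. Since $d_q$ is $1$-Lipschitz,
\[
\big(P_td_q(x)-P_sd_q(y)\big)^2+\Big(\sqrt{V_td_q(x)}-\sqrt{V_sd_q(y)}\Big)^2\le W_2(h^x_t,h^y_s)^2 .
\]
Lemma \ref{distance} applies at $x$, and also at $y$ by \eqref{interior}. So the second term is $2(1-\lambda)^2t+o(t)$. By \eqref{W} the right side is at most $\delta^2(1-2\kappa t)+2N(1-\lambda)^2t+o(t)$, where $\kappa=\min\{K,K\lambda^2\}$. Hence
\[
m(x)\le\lambda^2m(y)-\kappa\delta+(N-1)(1-\lambda)^2/\delta .
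\]
Take $\lambda=\sn(d_q(y))/\sn(d_q(x))$ and multiply by $\sn(d_q(x))^2$. Let $y_\epsilon$ be the point of the geodesic with $d_q(y_\epsilon)=\epsilon$. Sum the inequality over consecutive points of finer and finer partitions of the segment from $y_\epsilon$ to $x$. With $R=d_q(x)$ we obtain
\[
\sn(R)^2m(x)-\sn(\epsilon)^2m(y_\epsilon)\le\int_\epsilon^R\big((N-1)\sn'^2-K\sn^2\big)=(N-1)\big[\sn\sn'\big]_\epsilon^R .
\]
By \eqref{moment}, $m(y_\epsilon)\le C/\epsilon$. Letting $\epsilon\to0$ proves (i).

(iii) Let $0\le\varphi\in C_c^\infty(0,R_0)$, and let $\psi'=\varphi$. Integrate \eqref{taylor} for $U=d_q$ against the invariant measure $\mu$. The quotients $(\psi(P_td_q)-\psi(d_q))/t$ are bounded above for small $t$, by \eqref{moment}. So Fatou's lemma and (i) give
\[
\int\Big(\varphi'+(N-1)\frac{\sn'}{\sn}\varphi\Big)d\nu\ge0,\qquad\nu=(d_q)_\star\mu .
\]
This says that the distribution $\sn^{1-N}\nu$ is a nonincreasing function on $(0,R_0)$. The claim follows by integration.
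\end{proof}

\section{Tangent cones and rectifiability}

Fix a countable dense set $Q\subset X$. Put $\rho_q=d_q\wedge1$ and $Q_x=\{q\in Q:0<d(q,x)<1\}$. Then $|\nabla\rho_q|(x)=1$ for $q\in Q_x$. Let $n(x)\in\mathbb N\cup\{\infty\}$ be the rank of the infinite matrix $(\Gamma(\rho_q,\rho_{q'})(x))_{q,q'\in Q_x}$. This is a Borel function. We call $x$ \emph{good} if the following hold.
\begin{itemize}
\item[(a)] $f\mapsto|\nabla f|^2(x)$ is a quadratic form on the span of the $\rho_q$, $q\in Q$.
\item[(b)] $x$ is a Lebesgue point of $|\nabla f|^2$ for each rational combination $f$ of the $\rho_q$, and of the indicator function of each level set of $n$.
\item[(c)] $P_td_q(x)-d_q(x)=O(t)$ as $t\to0$, for each $q\in Q_x$.
\end{itemize}

\begin{lemma}\label{good}
We have $\|P_t(\rho_q^2)-\rho_q^2\|_1\le Ct$, and $\mu$-almost every point is good.
\end{lemma}
\begin{proof}
By Proposition \ref{energy}, at almost every point the parallelogram identity holds for all rational combinations. This gives (a). Property (b) holds almost everywhere by the Lebesgue differentiation theorem.

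Let $f=\rho_q^2$. By \eqref{moment}, $P_tf-f\le Ct$. With \eqref{excessive} this gives the $L^1$ bound. So $g_t=(f-e^{-t}P_tf)/t$ satisfies $\|g_t\|_1\le C$. For $T=e^{-\tau}P_\tau$ we have $g_{m\tau}=\frac1m\sum_{j<m}T^jg_\tau$. Apply the maximal ergodic theorem with $\tau=2^{-i}$, and let $i\to\infty$. Since $g_t(x)$ is continuous in $t$, we find that $\sup_t|g_t(x)|<\infty$ for almost every $x$. For $q\in Q_x$ we have $f-f(x)=2d_q(x)(d_q-d_q(x))+O(d_x^2)$, and (c) follows.
\end{proof}

We will twice use the following fact: a nonnegative quadratic form that vanishes on a spanning set is zero.

\begin{lemma}\label{rank}
Let $r_i\to0$, and suppose that $(X,d/r_i,(h_{r_i^2t})_t,x_i)$ converges to a space of rank $m$. Then $h^{x_i}_{r_i^2}(\{n\ge m\})\to1$.
\end{lemma}
\begin{proof}
Write the limit as $\R^m\times Y$ with base point $(0,y)$. Let $E\subset\R^m$ consist of the unit vectors $e_j$ and $e_{jl}=(e_j+e_l)/\sqrt2$, $j<l$. For $e\in E$, approximate the points $(-Re,y)$ by points of $Q$, and let $R\to\infty$ slowly. We obtain $q^e_i\in Q$ such that $d(q^e_i,x_i)\to0$ and $d(q^e_i,x_i)/r_i\to\infty$, and such that $f^e_i=\rho_{q^e_i}$ satisfies $(f^e_i-f^e_i(x_i))/r_i\to\langle e,\cdot\rangle$.

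Put $\nu_i=h^{x_i}_{r_i^2}$. Consider the quadratic forms on $\R^E$ given by
\[
A_i(\lambda)=\int\Big|\nabla\sum_e\lambda_ef^e_i\Big|^2d\nu_i,\qquad A_0(\lambda)=\Big|\sum_e\lambda_ee\Big|^2 .
\]
The $A_i$ are at most $1$ on the basis vectors. Let $A$ be a limit point. The variance of $\langle v,\cdot\rangle$ under the limit kernel at time $1$ is $2|v|^2$. So \eqref{G2} gives $A\ge A_0$. Since $A_0=1$ on the basis vectors, $A=A_0$. Thus $A_i\to A_0$, and in particular
\[
\int\big|\nabla\big(f_i^{e_j}+f_i^{e_l}-\sqrt2f_i^{e_{jl}}\big)\big|^2d\nu_i\to0 .
\]
With $\nu_i$-probability tending to one, a point $z$ has $q^e_i\in Q_z$, and hence $|\nabla f^e_i|(z)=1$, for all $e\in E$. Therefore the matrix $(\Gamma(f_i^{e_j},f_i^{e_l}))_{j,l}$ tends to the identity in probability. The claim follows.
\end{proof}

The last step of the next proof uses iterated tangents, as in \cite{GMR}.

\begin{proposition}\label{tangent}
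Let $x$ be good. Then $1\le n(x)\le N$, and every tangent cone at $x$ is $\R^{n(x)}$ with its standard heat kernel. If $f$ lies in the span of the $\rho_q$, $q\in Q_x$, then every blow-up $\hat f$ is linear, and $|\nabla\hat f|=|\nabla f|(x)$.
\end{proposition}
\begin{proof}
Let $\R^m\times Y$ be a tangent cone of rank $m$, obtained with scales $r_i$. Pass to a subsequence along which all $\rho_q$ have blow-ups. By (c) and Lemma \ref{distance}, $\hat\rho_q$ is a linear function on $\R^m$ with unit gradient for each $q\in Q_x$. So $\hat f$ is linear for each $f$ in their span. By (b) and Lemma \ref{bloup} with $G=|\nabla f|^2$, the quadratic form $|\nabla f|^2(x)-|\nabla\hat f|^2$ is nonnegative. It vanishes on each $\rho_q$, so it is zero. In particular, $1\le n(x)\le m\le N$.

By (b) and Lemma \ref{measure}(iii),
\begin{equation}\label{density}
h^{x_i}_{\epsilon^2r_i^2}(\{n=n(x)\})\to1\qquad\text{if }\epsilon>0\text{ and }d(x_i,x)=O(r_i).
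\end{equation}
For $x_i=x$ and $\epsilon=1$, Lemma \ref{rank} now gives $m=n(x)$.

Suppose that $Y$ is not a point, and let $y$ be an interior point of a geodesic in $Y$. By Theorem \ref{split}, a tangent cone $T'$ of $\R^m\times Y$ at $(0,y)$ has rank at least $m+1$. Choose $x_i\in X$ that converge to $(0,y)$ in the rescaled spaces. By a diagonal argument there are a subsequence and numbers $\epsilon_i\to0$ such that $(X,d/(\epsilon_ir_i),x_i)$ converges to $T'$, and such that \eqref{density} still holds with $\epsilon_i$ in place of $\epsilon$. Lemma \ref{rank} gives $n(x)\ge m+1$, a contradiction.
\end{proof}

\begin{proposition}\label{charts}
Let $\epsilon>0$ and $1\le k\le N$. Up to a $\mu$-null set, $\{n=k\}$ is a countable union of Borel sets $\Omega$ with the following properties. There is $\varphi\in(\Lip_b)^k$ that is $(1+\epsilon)$-bi-Lipschitz on $\Omega$, and $\varphi_\star(\mu|_\Omega)$ is absolutely continuous. Moreover, for almost every $x$ the limit
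\[
\theta(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\omega_{n(x)}r^{n(x)}}
\]
exists in $(0,\infty)$, and $\mu=\theta\,\mathcal H^k$ on a subset of full measure of $\{n=k\}$.
\end{proposition}
\begin{proof}
For $q_1,\dots,q_k\in Q$ put $\Phi=(\rho_{q_1}^2,\dots,\rho_{q_k}^2)$ and
\[
G_{jl}=\Gamma(\Phi_j,\Phi_l)=4\rho_{q_j}\rho_{q_l}\Gamma(\rho_{q_j},\rho_{q_l}).
\]
Integrate \eqref{taylor} for $U=\Phi$, and use \eqref{excessive} and the $L^1$ bound of Lemma \ref{good}. This gives
\[
\Big|\int\sum_{j,l}G_{jl}\,\partial_j\partial_l\psi(\Phi)\,d\mu\Big|\le C\|\psi\|_{C^1}\qquad\text{for }\psi\in C_c^\infty(\R^k).
\]
Apply Theorem \ref{bkr} to $\nu=\Phi_\star\mu$, with $A$ the conditional expectation of $G$ given $\Phi$. The function $\det^{1/k}$ is concave on nonnegative matrices, so $\Phi_\star((\det G)^{1/k}\mu)\le(\det A)^{1/k}\nu$. Hence $\Phi_\star(\mu|_{\{\det G>0\}})$ is absolutely continuous.

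Let $x$ be good with $n(x)=k$. Choose $q_1,\dots,q_k\in Q_x$ with $\det G(x)>0$. By Proposition \ref{tangent}, every blow-up of $G(x)^{-1/2}\Phi$ at $x$ is a linear isometry of $\R^k$. So there are an invertible rational matrix $B$ and a rational $\delta>0$ such that $\varphi=B\Phi$ satisfies
\[
(1+\epsilon)^{-1}d(x,y)\le|\varphi(y)-\varphi(x)|\le(1+\epsilon)d(x,y)\qquad\text{for all }y\in B_\delta(x).
\]
There are countably many choices of $q_1,\dots,q_k$, $B$ and $\delta$. For each choice, take the Borel set of points $x$ with $n(x)=k$ and $\det G(x)>0$ at which these inequalities hold. Divide it into pieces of diameter less than $\delta$. These pieces are the sets $\Omega$.

Let $w$ be the density of $\varphi_\star(\mu|_\Omega)$. Apply the Lebesgue differentiation theorem in $X$ and in $\R^k$. For almost every $x\in\Omega$, it shows that all limit points of $\mu(B_r(x))/\omega_kr^k$ agree with $w(\varphi(x))\in(0,\infty)$ up to a factor $(1+\epsilon)^k$. The same is true of the density of $\mu|_\Omega$ with respect to $\mathcal H^k$. Letting $\epsilon\to0$ along a sequence proves the remaining claims.
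\end{proof}

\section{Entropy of the kernels and constancy of the dimension}

Let $\A=D(\Delta_\mu)\cap L^\infty(\mu)$, and put $\|u\|_*^2=\|\Delta_\mu u\|_2^2+\E(u)$. The space $\A$ contains $e^{s\Delta_\mu}f$ for all bounded $f$ and $s>0$. So it is dense in $D(\E)$. Moreover,
\begin{equation}\label{orth}
\text{every $g\in L^2(\mu)$ that is orthogonal to $\Delta_\mu\A$ is constant.}
\end{equation}
Indeed, for such $g$ we have $\Delta_\mu e^{s\Delta_\mu}g=0$, so $e^{s\Delta_\mu}g$ has zero energy. This section proves the following estimate.

\begin{theorem}\label{key}
For all $r\in(0,1]$ and $u\in\A$,
\[
\Big|\int\log\mu(B_r(x))\,\Delta_\mu u(x)\,d\mu(x)\Big|\le C\|u\|_* .
\]
\end{theorem}

The idea is to regard the defect in the gradient estimate \eqref{G4} as a nonnegative quadratic form. On $u$ it is of order $t$. On the logarithm of the density of $h^x_t$ it is of order $1/t$. So the mixed term is bounded, by the Cauchy-Schwarz inequality. The next two lemmas provide the two orders of magnitude. Some care is needed because $P_t$ is not the semigroup of $\Delta_\mu$.

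\begin{lemma}\label{defect}
For $u\in\A$ put $\delta_t=e^t\E(u)-e^{2Kt}\E(P_tu)\ge0$. Then
\[
\delta_t+\E(u-P_tu)\le Ct\|u\|_*^2,\qquad\|u-P_tu\|_2\le Ct\|u\|_* .
\]
\end{lemma}
\begin{proof}
First let $u\in\Lip_b$. The function $s\mapsto e^{(2K-1)s}\E(P_su)$ is nonincreasing, so $\delta_s$ is nonnegative and nondecreasing. Integrating \eqref{G3} gives $\|\partial_sP_su\|_2^2\le\frac N{2a_s}\delta_s$. Hence
\[
\|u-P_tu\|_2\le\ell_t\,\delta_t^{1/2}.
\]
By density this holds for all $u\in D(\E)$. For $u\in\A$ we then have
\[
\E(u-P_tu)+\E(u)-\E(P_tu)=2\E(u,u-P_tu)\le2\ell_t\,\delta_t^{1/2}\|\Delta_\mu u\|_2 .
\]
Also $\delta_t\le\E(u)-\E(P_tu)+Ct\E(u)$, and $\ell_t^2\le Ct$. Both claims follow by absorbing $\delta_t^{1/2}$.
\end{proof}

Let $p_t^x$ be the density of $h^x_t$ with respect to $\mu$. It is positive almost everywhere.

\begin{lemma}\label{fisher}
For each $r\le1$ there are $t\in[r^2/2,r^2]$ and a Borel function $J\ge0$ with $\int J\,d\mu\le C/t$, such that $\sqrt{p^x_t}\in D(\E)$ and $\E(\sqrt{p^x_t})\le J(x)$ whenever $J(x)<\infty$.
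\end{lemma}
\begin{proof}
Fix $x$ and $t,\tau>0$, and let $\phi=\sqrt{p^x_t}$. Let $(\xi,\xi')$ be a random pair, where $\xi$ has law $\mu$ and $\xi'$ has conditional law $h^\xi_\tau$. Define $\psi$ by $\psi(\xi')=\mathbb E[\phi(\xi)|\xi']$, and put $w=P_\tau\psi$. The density of $h^x_{t+\tau}$ with respect to $\mu P_\tau$ is $\mathbb E[\phi(\xi)^2|\xi']$.

Every random variable $F\ge0$ satisfies $\Var F\le\mathbb E[F^2\log(F^2/\mathbb EF^2)]$. To see this, normalize $\mathbb EF^2=1$ and use $\log F\ge1-1/F$. Apply this to $\phi(\xi)$ conditionally on $\xi'$. With \eqref{excessive} we get
\[
\eta:=\mathbb E\phi(\xi)^2-\mathbb E\psi(\xi')^2\le S_t(x)-\Ent(h^x_{t+\tau}|\mu P_\tau)\le S_t(x)-S_{t+\tau}(x)+\tau .
\]
On the other hand, $\int\phi w\,d\mu=\mathbb E\psi(\xi')^2$. By \eqref{G1}, applied to truncations of $\psi$, it follows that
\[
\eta=\|\phi-w\|_2^2+\int V_\tau\psi\,d\mu\ge\|\phi-w\|_2^2+2a_\tau\E(w).
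\]
In particular, $S_t(x)-t$ is nonincreasing in $t$. Put
\[
J_t(x)=1+\liminf_{j\to\infty}j\big(S_t(x)-S_{t+1/j}(x)\big).
\]
If $J_t(x)<\infty$, then along a sequence $\tau\to0$ we have $w\to\phi$ in $L^2$ and $\limsup\E(w)\le J_t(x)$. So $\phi\in D(\E)$ and $\E(\phi)\le J_t(x)$.

By monotonicity and Lemma \ref{measure}(i),(ii),
\[
\int_{r^2/2}^{r^2}J_t(x)\,dt\le S_{r^2/2}(x)-S_{r^2}(x)+1\le C .
\]
The function $S$ is lower semicontinuous, so $J_t(x)$ is Borel in $(t,x)$. Fubini's theorem gives the required $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Let $t$ and $J$ be as in Lemma \ref{fisher}, and write $p^x=p^x_t$.

\textbf{1.} We truncate the entropy. Let $\chi\in C_c^\infty(0,\infty)$ with $0\le\chi\le1$. Define $\beta$ by $\beta''(p)=\chi(p)/p$ and $\beta(1)=\beta'(1)=0$. Put
\[
S^\chi(x)=\int\beta(p^x)\,d\mu,\qquad f_x=\beta'(p^x).
\]
The derivative $\beta'$ is bounded. So $f_x$ is bounded, and $S^\chi\in\Lip_b$ by \eqref{H} and Pinsker's inequality. Since $0\le\beta''(p)\le1/p$,
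\[
0\le\beta(p')-\beta(p)-\beta'(p)(p'-p)\le p'\log(p'/p)-p'+p .
\]
Insert $p=p^x$ and $p'=p^y$, integrate, and use \eqref{H}. We obtain
\begin{equation}\label{touch}
0\le S^\chi(y)-S^\chi(x)-\big(P_tf_x(y)-P_tf_x(x)\big)\le\frac{d(x,y)^2}{4a_t}.
\end{equation}
So $|\nabla(S^\chi-P_tf_x)|(x)=0$ for every $x$.

\textbf{2.} Suppose that $J(x)<\infty$. By the chain rule, $f_x\in D(\E)$ and $p^x\Gamma(f_x)\le4\Gamma(\sqrt{p^x})$. Likewise $p^x\Gamma(u,f_x)=\Gamma(u,\zeta(p^x))$, where $\zeta(p)=\int_0^p\chi\in[0,p]$. Integrating these relations gives
\begin{equation}\label{twobounds}
P_t\Gamma(f_x)(x)\le4J(x),\qquad|P_t\Gamma(u,f_x)(x)|=\Big|\int\zeta(p^x)\Delta_\mu u\,d\mu\Big|\le P_t|\Delta_\mu u|(x).
\end{equation}
By \eqref{touch}, \eqref{G4} and the first bound, $|\nabla S^\chi|^2\le CJ$. Hence
\begin{equation}\label{energyS}
\E(S^\chi)\le C/t .
\end{equation}

\textbf{3.} For bounded Borel $f$ let $q_x(f)=|\nabla P_tf|^2(x)$. This is the square of a seminorm, and by \eqref{G1} it is continuous in $L^2(h^x_t)$. Fix a countable family of Lipschitz functions that is uniformly dense in $C_c(X)$. By Proposition \ref{energy}, for almost every $x$ the parallelogram identity for $q_x$ holds on this family. For these $x$, $q_x$ is a quadratic form on \emph{all} bounded Borel functions. In particular we may insert $f_x$. By \eqref{touch}, the associated bilinear form satisfies
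\[
q_x(u,f_x)=\Gamma(P_tu,S^\chi)(x).
\]
By \eqref{G4},
\[
D_x(f)=P_t\Gamma(f)(x)-e^{2Kt}q_x(f)
\]
is a nonnegative quadratic form on the bounded $f\in D(\E)$ with $P_t\Gamma(f)(x)<\infty$. For almost every $x$ this space contains $u$ and $f_x$. The Cauchy-Schwarz inequality for $D_x$, together with \eqref{twobounds}, gives
\[
e^{2Kt}|\Gamma(P_tu,S^\chi)(x)|\le P_t|\Delta_\mu u|(x)+2D_x(u)^{1/2}J(x)^{1/2}.
\]
By \eqref{excessive} and Lemma \ref{defect}, $\int D_x(u)\,d\mu(x)\le\delta_t\le Ct\|u\|_*^2$. Since $\int J\,d\mu\le C/t$, we conclude that $|\E(P_tu,S^\chi)|\le C\|u\|_*$.

\textbf{4.} Lemma \ref{defect} and \eqref{energyS} also give $|\E(u-P_tu,S^\chi)|\le C\|u\|_*$. Adding the two estimates,
\[
\Big|\int S^\chi\,\Delta_\mu u\,d\mu\Big|=|\E(u,S^\chi)|\le C\|u\|_* .
\]
The constant does not depend on $\chi$. As $\chi\uparrow1$ we have $0\le\beta(p)\uparrow p\log p-p+1$, so $S^\chi\to S_t$ in $L^2(\mu)$. Finally, $|S_t(x)+\log\mu(B_r(x))|\le C$ by Lemma \ref{measure}.
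\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i), (ii) and (iv)]
By Proposition \ref{charts},
\[
\frac{\log\mu(B_r(x))}{\log r}\to n(x)\qquad\text{as }r\to0
\]
almost everywhere. By \eqref{dominate} the convergence holds in $L^2(\mu)$. Divide the estimate of Theorem \ref{key} by $|\log r|$ and let $r\to0$. We get $\int n\,\Delta_\mu u\,d\mu=0$ for all $u\in\A$. By \eqref{orth}, $n$ is constant almost everywhere. Now (i) and (ii) are Propositions \ref{tangent} and \ref{charts}.

For (iv) we let constants depend on $D$. By the invariance of $\mu$, \eqref{G0} and \eqref{G2},
\[
\Var_\mu f=\int V_1f\,d\mu+\Var_\mu(P_1f)\le C\int V_1f\,d\mu\le C\E(f).
\]
So $\Delta_\mu$ has a spectral gap, and $\|u\|_*\le C\|\Delta_\mu u\|_2$. By \eqref{orth}, $\Delta_\mu\A$ is dense in the space of $L^2$ functions of mean zero. Theorem \ref{key} therefore bounds the variance of $\log\mu(B_r(\cdot))$ for $r\le1$, and this is (iv). For $r>1$ we have $c\le\mu(B_r(x))\le1$ by Lemma \ref{measure}(i).
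\end{proof}

\section{Identification of the drift}

It remains to prove Theorem \ref{main}(iii). Fix disjoint charts $(\Omega,\varphi)$ as in Proposition \ref{charts}, with $\epsilon=1$. A measurable vector field is given by a Borel map $\Omega\to\R^n$ on each chart. We write $du$ for the approximate differential of $u\circ\varphi^{-1}$. The next lemma shows that it exists for every $u\in D(\E)$. The use of a semigroup maximal function for this purpose goes back to \cite{ABT}.

\begin{lemma}\label{lusin}
For $u\in D(\E)$ let $M_u^2=\sup_{t\le1}\frac1t\int_0^tP_s\Gamma(u)\,ds$. Then $\mu(M_u>\Lambda)\le C\E(u)/\Lambda^2$. For $x,y$ outside a null set, with $d(x,y)\le1$,
\[
|u(x)-u(y)|\le Cd(x,y)\big(M_u(x)+M_u(y)\big).
\]
\end{lemma}
\begin{proof}
The first claim is the maximal ergodic theorem. Since $M_u$ is subadditive in $u$, it suffices to prove the second claim for $u\in\Lip_b$. Let $r=d(x,y)$. Choose $t\in[r^2/2,r^2]$ with
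\[
P_t\Gamma(u)(x)+P_t\Gamma(u)(y)\le2M_u(x)^2+2M_u(y)^2.
\]
By \eqref{G0} and \eqref{G2}, $|P_tu(x)-P_tu(y)|\le Cr(M_u(x)+M_u(y))$. By \eqref{G3} and the Cauchy-Schwarz inequality on dyadic intervals,
\[
|u-P_tu|\le C\int_0^ts^{-1/2}(P_s\Gamma(u))^{1/2}ds\le CrM_u .\qedhere
\]
\end{proof}

Thus $du$ exists almost everywhere, and $|du|\le CM_u$. By the theorems of Rademacher and Whitney, each chart is covered, up to a null set, by countably many sets on which $u$ is a $C^1$ function of $\varphi$.

\begin{proof}[Proof of Theorem \ref{main}(iii)]
The first statement is Proposition \ref{energy}. For $u\in\A$ the quotients $(P_tu-u)/t$ are bounded in $L^2(\mu)$, by Lemma \ref{defect}. Since $L^2(\mu)$ is reflexive, $u\in D(L)$. Put $\mathcal Zu=Lu-\Delta_\mu u$.

\textbf{1.} Let $U\in\A^m$ take values in a closed cube $I$, and let $\psi$ be smooth. The components of $P_sU$ lie in $\Lip_b\cap D(L)$. Integrate \eqref{taylor} for $P_sU$, divide by $t$, and use \eqref{excessive}. Letting $t\to0$ and then $s\to0$, we get
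\[
\Big|\int\Big(\nabla\psi(U)\cdot LU+\sum_{j,l}\partial_j\partial_l\psi(U)\Gamma(u_j,u_l)\Big)d\mu\Big|\le2\sup_I|\psi| .
\]
By the chain rule, the second term has integral $-\int\nabla\psi(U)\cdot\Delta_\mu U\,d\mu$. Hence
\begin{equation}\label{firstorder}
\Big|\int\nabla\psi(U)\cdot\mathcal ZU\,d\mu\Big|\le2\sup_I|\psi| .
\end{equation}
By approximation this holds for all $\psi\in C^1(\R^m)$.

\textbf{2.} Let $g\in C^1(\R^m)$ and $u_0\in\A$. Choose $\eta\in C_c^\infty(\R)$ with $\eta'(0)=1$. Apply \eqref{firstorder} to $(u_0,U)$, with $\psi(v_0,v)=v_0\,\epsilon\,\eta(g(v)/\epsilon)$. Letting $\epsilon\to0$ gives $\int_{\{g(U)=0\}}u_0\,\nabla g(U)\cdot\mathcal ZU\,d\mu=0$. Since $\A$ is dense in $L^2(\mu)$,
\begin{equation}\label{local}
\nabla g(U)\cdot\mathcal ZU=0\qquad\text{almost everywhere on }\{g(U)=0\}.
\end{equation}

\textbf{3.} Let $u_1,u_2,\ldots\in\A$ be dense in $D(\E)$. The components of each $\varphi$ lie in $D(\E)$. By Lemma \ref{lusin}, their differentials are limits in measure of differentials $du_j$. So the $du_j$ span $(\R^n)^*$ almost everywhere. After subdividing the charts, we may assume that on each chart some $U=(u_{j_1},\dots,u_{j_n})$ has invertible differential. Define $Z_\mu$ on this chart by $dU(Z_\mu)=\mathcal ZU$.

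Let $u\in\A$. By the remark after Lemma \ref{lusin} and the inverse function theorem, the chart is covered, up to a null set, by countably many sets on each of which $u=F(U)$ for some $F\in C^1(\R^n)$. Apply \eqref{local} to $(u,U)$ with $g(v_0,v)=v_0-F(v)$. Almost everywhere on such a set we obtain
\[
\mathcal Zu=\nabla F(U)\cdot\mathcal ZU=\nabla F(U)\cdot dU(Z_\mu)=du(Z_\mu).\qedhere
\]
\end{proof}

\begin{remark}
Lemma \ref{defect} also gives $\|du(Z_\mu)\|_2\le C(K,N)\|u\|_*$ for $u\in\A$. If $X$ is compact, then $Z_\mu$ is divergence free, in the sense that $\int du(Z_\mu)\,d\mu=0$ for $u\in\A$. On a closed manifold with $\mu=e^{-f}\mathrm{vol}$, it is the field $Z+\nabla f$.
\end{remark}

\end{document}
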